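# Monotone formulas of size O(n^4.64) for majority, via channel polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Valiant proved in 1984 that majority has monotone formulas of size $O(n^{5.3})$. Whether his exponent can be lowered has remained open. We show that it can, by constructing monotone formulas of size $O(n^{4.64})$ and depth $4.64\log_2 n+O(1)$. For threshold $t$ we obtain size $O(t^{3.64}\,n\log n)$, improving Boppana's bound. We also give a deterministic polynomial-time construction of depth $20\log_2 n+O(1)$. The main construction reads the erasure indicators of a polar code as a monotone circuit that preserves Hamming weight.

## 1. Introduction

A *monotone formula* is a binary tree of AND and OR gates whose leaves are variables or constants. Its size is its number of leaves, so depth $\Delta$ implies size at most $2^\Delta$. Logarithms are to base 2, and $|x|$ is the Hamming weight of $x$.

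The threshold function $\mathrm{Th}^n_t:\{0,1\}^n\to\{0,1\}$ equals 1 exactly when $|x|\ge t$. Majority is the case $t=\lfloor n/2\rfloor+1$. Let $D(n,t)$ be the least depth of a monotone formula for $\mathrm{Th}^n_t$.

### Previous results

Put $\alpha=1/\log(\sqrt5-1)\approx3.27$.

* Valiant [17] gave a randomized construction for majority of size $O(n^{\alpha+2})$ and depth $(\alpha+2)\log n+O(1)$. The exponent is about 5.27 and is usually quoted as 5.3. To my knowledge it has not been improved; see [12]. The best lower bound is $\Omega(n^2)$ [11].
* Boppana [4] obtained size $O(t^{\alpha+1}n\log n)$ for $\mathrm{Th}^n_t$.
* Boppana [4] and Dubiner and Zwick [7] showed that Valiant's exponent is optimal for his method, which is amplification by read-once formulas.
* In more general models, majority has undirected monotone contact networks of size $O(n^{4.99})$ [6]. It also has monotone circuits with $O(n^3)$ gates and depth $5.3\log n+O(1)$ [9].
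* Deterministic constructions of logarithmic depth come from the AKS sorting network [1] and its descendants. The best depth I know for these networks is about $1830\log n$ [5]. Inserting Valiant's formulas into the network of large sorters in [5] still gives a constant in the hundreds.

### New results

All implied constants in the following theorems are absolute, and $n\ge2$.

**Theorem 1.** For all $1\le t\le n$, the function $\mathrm{Th}^n_t$ has a monotone formula of depth $4.64\log n+O(1)$, and hence of size $O(n^{4.64})$.

**Theorem 2.** For all $1\le t\le n$, the function $\mathrm{Th}^n_t$ has a monotone formula of size $O(t^{3.64}\,n\log n)$.

**Theorem 3.** Given $1\le t\le n$, a deterministic algorithm outputs in time $\mathrm{poly}(n)$ a monotone formula for $\mathrm{Th}^n_t$ of depth $20\log n+O(1)$.

A monotone formula is a series-parallel contact network, so Theorem 1 also improves [6]. The formula can be realized as a circuit of the same depth with $O(n^2\log n)$ gates, which improves both of the parameters quoted from [9].

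The constants above use a published computer-assisted estimate for polar codes [16]. Section 6 proves a weaker estimate by hand. It gives 4.81, 3.81 and 21 in place of 4.64, 3.64 and 20, so the improvement over Valiant does not depend on any computation.

### The idea and its sources

Bastani Parizi and Telatar [3] studied Arıkan's polar transform of the erasure channel through the *joint* distribution of the erasure indicators. In their description, one step maps two indicators $(E,E')$ to $(E\vee E',\,E\wedge E')$. They used this description to estimate block error probabilities.

We use it as a monotone circuit. The outputs always have the same weight as the input. On a random input, all but $O(N^{0.73})$ of the $N$ outputs can be predicted simultaneously. We check the outputs that are predicted to be 1 and recurse on the unpredictable ones.

Because weight is conserved, this test never accepts an input that is too light. Its one-sided error can be removed at a cost of a factor $n$ in size, whereas Valiant's two-sided error costs a factor $n^2$. The barriers of [4, 7] do not apply because our leaves are not sampled independently.

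Theorem 3 also uses the second-moment step of [3]: by Cauchy–Schwarz, $K$ indicators whose correlation coefficients are at most $1/K$ behave almost as if they were pairwise independent.

Several other ingredients have precedents. Leighton and Plaxton [15] applied the same comparator network recursively to sort random inputs. Covering all inputs by one-sided tests is standard; see [14] for a recent use. The geometrically growing bags in Section 5 follow [1]. Combining pairwise independence with expanders follows [8].

## 2. The erasure network

Let $N=2^d$. For $s\in\{-,+\}^d$ define $E_s:\{0,1\}^N\to\{0,1\}$ recursively. For $d=0$ it is the single input bit. If $y=(y',y'')$ is split into halves, put

$$E_{s-}(y)=E_s(y')\vee E_s(y''),\qquad E_{s+}(y)=E_s(y')\wedge E_s(y'').$$

Each $E_s$ is a monotone formula of depth $d$. Since $(u\vee v)+(u\wedge v)=u+v$ for bits $u,v$, induction gives

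$$\sum_s E_s(y)=|y|\qquad\text{for every }y. \tag{1}$$

Let $Z_s(z)$ be the probability that $E_s=1$ when the inputs are independent Bernoulli$(z)$ bits. Then

$$Z_{s-}=2Z_s-Z_s^2,\qquad Z_{s+}=Z_s^2 .$$

These are the erasure probabilities of the polarized channels. Given $z$, partition $\{-,+\}^d$ into

$$L=\Big\{s:Z_s(z)\le\tfrac1{8N}\Big\},\qquad H=\Big\{s:Z_s(z)\ge1-\tfrac1{8N}\Big\},$$

and the remaining set $U$. Call $\mu\ge2$ **admissible** if there is a constant $c\ge1$ such that

$$|U|\le cN^{1-1/\mu}\qquad\text{for all }d\ge0\text{ and all }z\in[0,1].$$

**Lemma 4.** The value $\mu=3.639$ is admissible.

*Proof.* Mondelli, Hassani and Urbanke prove the following [16, Theorems 1 and 2; the inequality is the last display in the proof of their Theorem 1]. For each $p\in(0,1)$ there is a constant $c_p$, independent of $z$ and $d$, such that

$$\#\{s:Z_s(z)\le p/N\}\ \ge\ (1-z)N-c_pN^{1-1/3.639}.$$

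With $p=1/8$ this bounds $|L|$ from below. If $\bar s$ is $s$ with all signs flipped, then $1-Z_s(z)=Z_{\bar s}(1-z)$. Hence also $|H|\ge zN-c_pN^{1-1/3.639}$. Adding the two bounds proves the lemma. ∎

From now on, fix any admissible $\mu$ with its constant $c$, and put $\gamma=1-1/\mu$.

**Lemma 5.** Let $0\le t\le N$, and define $L,H,U$ using $z=t/N$. Let $y$ be uniform among the strings of weight $t$. With probability at least $1/2$, we have $E_s(y)=0$ for all $s\in L$ and $E_s(y)=1$ for all $s\in H$.

*Proof.* Let $A$ be the event that $E_s=1$ for some $s\in L$. For independent Bernoulli$(z)$ inputs, the union bound gives $\Pr[A]\le1/8$.

Let $p_j$ be the probability of $A$ for a uniform string of weight $j$. Since $A$ is an increasing event, $p_j$ is nondecreasing in $j$. A binomial distribution with integer mean has that mean as a median [10]. Therefore

$$\tfrac18\ \ge\ \sum_{j\ge t}\Pr[\mathrm{Bin}(N,t/N)=j]\,p_j\ \ge\ \tfrac12p_t ,$$

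so $p_t\le1/4$.

The event that $E_s=0$ for some $s\in H$ is decreasing. The same argument, summing over $j\le t$, bounds its probability by $1/4$. ∎

## 3. Proof of Theorem 1

For $0\le t\le n$, an **$(n,t)$-test** is a random monotone formula $F$ on $n$ variables with two properties:

* if $|x|<t$, then $F(x)=0$ with probability 1;
* for each fixed $x$ with $|x|=t$, we have $\Pr[F(x)=1]\ge1/2$.

Its depth is the largest depth in its support. Let $\tau(n,t)$ be the least depth of an $(n,t)$-test, and put $\tau(n)=\max_t\tau(n,t)$. Setting variables to 0 shows that both quantities are nondecreasing in $n$.

If the second property holds only with $1/4$ in place of $1/2$, then the OR of four independent copies is a test. This adds 2 to the depth.

**Lemma 6.** $D(n,t)\le\tau(n,t)+\big\lceil\log\big(1+\log\binom nt\big)\big\rceil$.

*Proof.* Take the OR of $1+\lfloor\log\binom nt\rfloor$ independent tests. It rejects every input of weight less than $t$. The expected number of rejected inputs of weight $t$ is less than 1, so some outcome accepts all of them. By monotonicity, that outcome also accepts every heavier input. ∎

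**Lemma 7.** If $N=2^d$, then

$$\tau(N)\le d+3+\max\{d,\ \tau(\lfloor cN^\gamma\rfloor)\}.$$

*Proof.* Fix $t$, take $L,H,U$ as in Lemma 5, and put $t'=t-|H|$. On the event of Lemma 5, identity (1) gives

$$\sum_{s\in U}E_s(y)=t'.$$

That event has positive probability, so $0\le t'\le|U|$.

Let $\pi$ be a uniformly random permutation of the coordinates. Independently, let $F'$ be a $(|U|,t')$-test of least depth. Define

$$F(x)=\Big(\bigwedge_{s\in H}E_s(\pi x)\Big)\ \wedge\ F'\big((E_s(\pi x))_{s\in U}\big).$$

If $F(x)=1$, then at least $|H|+t'=t$ of the bits $E_s(\pi x)$ equal 1. By (1), $|x|\ge t$.

Now let $|x|=t$. Then $\pi x$ is uniform among the strings of weight $t$, so the event of Lemma 5 holds with probability at least $1/2$. Fix any $\pi$ for which it holds. The first factor equals 1, and $F'$ receives a fixed string of weight $t'$. It accepts this string with probability at least $1/2$. Hence $\Pr[F(x)=1]\ge1/4$.

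A balanced tree for the AND over $H$ has depth at most $d$. So $F$ has depth at most $d+1+\max\{d,\tau(|U|)\}$. The OR of four copies is the required test. ∎

The successive stages have depths of about $\log n,\ \gamma\log n,\ \gamma^2\log n,\dots$, which sum to $\mu\log n$. The next lemma makes this precise.

**Lemma 8.** There are constants $C_1,C_2\ge 0$ such that, for all $n\ge2$,

$$\tau(n)\le\mu\log n+C_1\log\log n+C_2 .$$

*Proof.* Put $m=\lfloor2cn^\gamma\rfloor$. Rounding $n$ up to a power of two, Lemma 7 gives

$$\tau(n)\le\log n+4+\max\{\log n+1,\ \tau(m)\}.$$

Fix $\gamma'\in(\gamma,1)$, and choose $n_0$ so that $2\le m\le n^{\gamma'}$ for all $n\ge n_0$. Choose $C_1$ with

$$C_1\log(1/\gamma')\ge4+\mu\log(2c).$$

Choose $C_2$ so that the claim holds for $2\le n<n_0$.

For $n\ge n_0$ we use induction. Since $\mu\gamma=\mu-1\ge1$, both terms in the maximum are at most

$$(\mu-1)\log n+\mu\log(2c)+C_1\log\log(n^{\gamma'})+C_2 .$$

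We have $\log\log(n^{\gamma'})=\log\log n-\log(1/\gamma')$. Adding $\log n+4$ therefore proves the claim. ∎

Since $\log\binom nt\le n$, Lemmas 6 and 8 give, for $n\ge4$,

$$D(n,t)\le(1+\mu)\log n+O(\log\log n). \tag{2}$$

Taking $\mu=3.639$ proves Theorem 1. ∎

**Remark.** The numbers $Z_s(t/N)$ are rationals with $O(N\log N)$ bits, so the recursively constructed test can be sampled in polynomial time. The OR of $2n$ samples computes $\mathrm{Th}^n_t$ on all inputs with probability at least $1-2^{-n}$.

If common subformulas are shared, the number of gates in one test satisfies $S(n)\le4S(\lfloor 2cn^\gamma\rfloor)+O(n\log n)$. Thus $S(n)=O(n\log n)$, and the whole circuit has $O(n^2\log n)$ gates.

## 4. Proof of Theorem 2

For small $t$ we first compress the input without increasing its weight. Put $D(n,j)=0$ when $j>n$, since the function is then constant.

**Lemma 9.** Let $1\le t\le n$, $1\le B\le n$ and $h\ge1$ be integers with $\binom t{h+1}B^{-h}\le\frac12$. Then $t\le Bh$ and

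$$\tau(n,t)\le\tau(Bh,t)+\max_{1\le j\le h}D(\lceil n/B\rceil,j)+2 .$$

*Proof.* Permute the variables at random and cut them into $B$ blocks of size at most $b=\lceil n/B\rceil$. Given that $i\ge1$ specified variables lie in one block, a further variable joins them with probability at most

$$\frac{b-i}{n-i}\le\frac{b-1}{n-1}\le\frac1B .$$

So if $|x|=t$, some block contains more than $h$ ones with probability at most $\binom t{h+1}B^{-h}\le1/2$.

On each block compute the thresholds $1,\dots,h$. The resulting $Bh$ bits have weight at most $|x|$. Equality holds when no block contains more than $h$ ones, which also shows $t\le Bh$. Feed these bits to an independent $(Bh,t)$-test, and take the OR of four copies of the whole construction. ∎

If $n\ge t^2$, Lemma 9 with $B=t^2$ and $h=1$ gives

$$\tau(n,t)\le\tau(t^2,t)+\log(n/t^2)+O(1). \tag{3}$$

Lemma 6 gives

$$D(n,t)\le\tau(n,t)+\log t+\log\log(2n)+1. \tag{4}$$

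By Lemma 8, $\tau(n,t)=O(\log 2t)$ whenever $n\le t^2$. Together with (3) and (4), this yields a preliminary bound for all $1\le t\le n$:

$$D(n,t)\le\log n+\log\log(2n)+O(\log2t). \tag{5}$$

This proves Theorem 2 for $t\le3$, so assume $t\ge4$.

Suppose first that $t\le n\le t^2$. Take $B=t$ and $h=\lceil\log t\rceil+1$. Lemma 9 applies because

$$\binom t{h+1}t^{-h}\le\frac t{(h+1)!}\le\frac t{2^h}\le\frac12 .$$

By (5), $D(\lceil n/t\rceil,j)\le\log(n/t)+O(\log\log t)$ for all $j\le h$. By Lemma 8, $\tau(th,t)\le\mu\log t+O(\log\log t)$. Hence

$$\tau(n,t)\le\log n+(\mu-1)\log t+O(\log\log t).$$

By (3), the same bound holds for $n>t^2$. Now (4) gives

$$D(n,t)\le\log n+\log\log n+\mu\log t+O(\log\log t).$$

Exponentiating with $\mu=3.639$ proves Theorem 2. ∎

## 5. Proof of Theorem 3

Let $k$ be a large constant power of two. Put $K=k^3$ and $q=4K$.

### 5.1 A constant number of nearly uncorrelated partitions

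We use the following consequence of a theorem of Alon [2]. For fixed even $q\ge4$ and all $r\ge r_0(q)$, one can construct in deterministic time $\mathrm{poly}(r)$ a $q$-regular graph on $r$ vertices whose nontrivial eigenvalues have absolute value at most $2\sqrt q$.

**Lemma 10.** Consider an array with $K$ columns and $r\ge r_0$ rows. One can construct in polynomial time partitions $P_\omega$, indexed by $\omega\in\mathbb F_q^2$, of its cells into $r$ blocks of size $K$, with the following property.

Fill the array with any bits, and let $z_i$ be the fraction of ones in column $i$. Let $X$ be the number of ones in a uniformly random block of a uniformly random $P_\omega$. Then

$$\mathbb EX=\sum_iz_i,\qquad \operatorname{Var}X\le2\sum_iz_i(1-z_i).$$

*Proof.* Take Alon's graph on the set of rows. By repeatedly removing perfect matchings from its bipartite double cover, write its adjacency matrix as a sum of $q$ permutation matrices. Call the permutations $\sigma_u$, $u\in\mathbb F_q$. The normalized adjacency operator $A$ has norm at most $2/\sqrt q=K^{-1/2}$ on functions of mean zero.

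Index the columns by distinct elements $i\in\mathbb F_q$. For each row $v$, block $v$ of $P_\omega$ takes from column $i$ the cell in row $\sigma_{\omega_1i+\omega_2}(v)$. These blocks partition the array.

Let $Y_i$ be the bit taken from column $i$ when $\omega$ and $v$ are uniform. Then $\mathbb EY_i=z_i$. Let $f_i$ be column $i$ minus the constant $z_i$. Under the uniform measure on rows, its norm is $s_i=\sqrt{z_i(1-z_i)}$.

For $i\ne j$, the indices $\omega_1i+\omega_2$ and $\omega_1j+\omega_2$ are uniform and independent of each other and of $v$. Hence

$$\operatorname{Cov}(Y_i,Y_j)=\langle Af_i,Af_j\rangle\le s_is_j/K .$$

By Cauchy–Schwarz,

$$\operatorname{Var}X\le\sum_is_i^2+\frac1K\Big(\sum_is_i\Big)^2\le2\sum_is_i^2. \qquad∎$$

### 5.2 One round

Let $m$ be a power of two and put $M=m^2$. Consider two lists $a,b\in\{0,1\}^M$. Call an entry of $a$ *wrong* if it is 1, and an entry of $b$ *wrong* if it is 0. Let $\Phi$ be the sum of the positions of the wrong entries:

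$$\Phi(a,b)=\sum_{i=1}^M i\,a_i+\sum_{i=1}^M i\,(1-b_i).$$

Suppose $m\ge k^2r_0$. For each $\omega\in\mathbb F_q^2$, define a monotone map $(a,b)\mapsto(a^\omega,b^\omega)$ as follows.

1. **Form bags.** The central bag consists of all $a_i,b_i$ with $i\le km$. For each $N=km,2km,4km,\dots,M/2$, an outer bag consists of all $a_i,b_i$ with $N<i\le2N$.
2. **Form blocks.** Arrange each bag in $K$ columns of equal length $r$, with the $a$-entries filling half of the columns and the $b$-entries the other half. Thus $r=2m/k^2$ for the central bag and $r=2N/K$ for an outer bag. Partition each bag by $P_\omega$.
3. **Sort.** Replace each block by the bits $y_j=\mathrm{Th}^K_j(\text{block})$, for $1\le j\le K$.
4. **Form new lists.** For $1\le j\le K/2$, send $y_{K/2+j}$ to $a^\omega$ and $y_{K/2+1-j}$ to $b^\omega$. Give both the label $jr$. Order each list by nondecreasing label, breaking ties in a fixed way.

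The wiring does not depend on the input. Both new lists have length $M$, and the total weight is preserved.

**Lemma 11.** If $|a|+|b|=M$ and $\Phi(a,b)\le M$, then for some $\omega$,

$$\Phi(a^\omega,b^\omega)\le12(\log K+2)\,M/k^2 .$$

*Proof.* **Positions are controlled by labels.** Fix one of the new lists and a number $W$. A bag with $r$ blocks contributes at most $\min\{W,Kr/2\}$ entries with label at most $W$. It contributes none if $r>W$.

The values of $r$ for the outer bags are distinct powers of two. At most $\log K$ of them lie in $(W/K,W]$. The outer bags with $r\le W/K$ contribute at most $W$ entries in total, and the central bag contributes at most $W$. So an entry with label $W$ has position at most $(\log K+2)W$.

It therefore suffices to show that the sum of the labels of the wrong outputs, averaged over $\omega$, is at most $12M/k^2$.

**The contribution of one bag.** Suppose a bag has $w$ wrong input entries. Let $e$ be its number of wrong $a$-entries minus its number of wrong $b$-entries. In every column, $z_i(1-z_i)$ is at most the fraction of wrong entries. Lemma 10 gives

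$$\mathbb EX=K/2+e/r,\qquad\operatorname{Var}X\le2w/r .$$

If a block has $|X-K/2|=u$, then its wrong outputs have labels $r,2r,\dots,ur$. These sum to at most $ru^2$. The bag has $r$ blocks, so its average contribution is at most

$$r^2\,\mathbb E(X-K/2)^2\le2wr+e^2. \tag{6}$$

**The terms $e^2$.** Every entry of an outer bag has position greater than $km$. So the outer bags together contain at most $M/(km)=m/k$ wrong entries, and their values of $e^2$ sum to at most $M/k^2$.

Since $|a|+|b|=M$, the values of $e$ over all bags sum to zero. Hence the central bag also has $e^2\le M/k^2$.

**The terms $2wr$.** Over the outer bags we have $\sum wN\le\Phi\le M$. Therefore

$$\sum2wr\le4M/k^3\le2M/k^2 .$$

The lists $a$ and $b$ have the same number $v$ of wrong entries, and $v(v+1)\le\Phi\le m^2$. So the central bag has $w\le2m$, and hence $2wr\le8M/k^2$.

Summing (6) over all bags gives at most $(1+1+2+8)M/k^2=12M/k^2$. ∎

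### 5.3 The recursion

Let $\ell$ be the largest power of two with $\ell^2\le k^2/(12(\log K+2))$. For large $k$ we have $2\le\ell\le k$ and $\log\ell=\log k-O(\log\log k)$.

For every power of two $m$ we construct a monotone formula $G_m(a,b)$ such that

* (i) $G_m(a,b)=0$ whenever $|a|+|b|<M$;
* (ii) $G_m(a,b)=1$ whenever $|a|+|b|=M$ and $\Phi(a,b)\le M$.

For $m<k^2r_0$, use any fixed formula for $\mathrm{Th}^{2M}_M$. Otherwise put $M'=(m/\ell)^2$ and

$$G_m(a,b)=\bigvee_{\omega\in\mathbb F_q^2}\Big(G_{m/\ell}\big(a^\omega_{\le M'},\,b^\omega_{\le M'}\big)\ \wedge\bigwedge_{i>M'}b^\omega_i\Big),$$

where the subscript $\le M'$ denotes the first $M'$ entries.

If some term equals 1, then the total weight is at least $M'+(M-M')=M$. This proves (i).

For (ii), Lemma 11 supplies an $\omega$ with $\Phi(a^\omega,b^\omega)\le M'$. No entry beyond position $M'$ can then be wrong. So the AND equals 1, and the truncated lists have total weight exactly $M'$ and potential at most $M'$. By induction, $G_{m/\ell}$ accepts them.

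Let $\Delta(m)$ be the depth of $G_m$. Using optimal formulas in the sorting step, we have

$$\Delta(m)\le C+\max\{\Delta(m/\ell),\,2\log m\},\qquad C=\max_jD(K,j)+2\log q+1 .$$

Since $C\ge2\log\ell$, induction gives $\Delta(m)\le(C/\log\ell)\log m+C'$. Here $C'\ge2\log\ell$ is a constant large enough to cover the base cases. By (2),

$$\frac C{\log\ell}\le\frac{3(3+\mu)\log k+O(\log\log k)}{\log k-O(\log\log k)} .$$

For $\mu=3.639$ the right side tends to $19.917$ as $k\to\infty$. Fix $k$ so that it is below 20.

Finally, let $m$ be the least power of two with $m\ge n$. Substitute

$$b=(x_1,\dots,x_t,1,\dots,1),\qquad a=(x_{t+1},\dots,x_n,0,\dots,0).$$

The total weight is $M-t+|x|$, and $\Phi\le t^2+(n-t)^2\le M$. Thus $G_m$ rejects when $|x|<t$ and accepts when $|x|=t$. By monotonicity it computes $\mathrm{Th}^n_t$.

The sorting formulas and the base cases are finitely many fixed objects. The wiring is computable in polynomial time, and the formula has polynomial size because its depth is logarithmic. This proves Theorem 3. ∎

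## 6. An admissible exponent proved by hand

**Proposition 12.** Every $\mu>1/\log(6/5)=3.801\ldots$ is admissible.

The proof uses the test-function method of [13, 16].

*Proof.* Define

$$Tf(z)=\tfrac12\big(f(z^2)+f(2z-z^2)\big).$$

Then $T^df(z)$ is the average of $f(Z_s(z))$ over $s\in\{-,+\}^d$. For $h_\beta(z)=(z(1-z))^\beta$ we have

$$Th_\beta=\tfrac12(a^\beta+b^\beta)\,h_\beta,\qquad a=z(1+z),\quad b=(1-z)(2-z).$$

**Step 1: $Th_{2/3}\le\frac56h_{2/3}$.** Put $u=z(1-z)\in[0,\frac14]$. Then $a+b=2-2u$ and $v:=ab=2u+u^2$. The quantity $S=a^{2/3}+b^{2/3}$ satisfies

$$S^3=(a^2+b^2)+3v^{2/3}S,\qquad a^2+b^2=4-12u+2u^2 .$$

If $S>5/3$, dividing by $S^3$ gives $\frac{125}{27}<a^2+b^2+5v^{2/3}$. It therefore suffices to prove

$$5v^{2/3}+2u^2-12u-\tfrac{17}{27}\le0. \tag{7}$$

For any $\theta>0$, the AM–GM inequality gives $v^{2/3}\le(2v/\theta+\theta^2)/3$. This yields the following upper bounds on the left side of (7).

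| Range of $u$ | $\theta$ | Upper bound |
|---|---|---|
| $[0,\frac1{12}]$ | $\frac12$ | $\frac{26}3u^2+\frac43u-\frac{23}{108}$ |
| $[\frac1{12},\frac15]$ | $\frac23$ | $7u^2-2u+\frac19$ |
| $[\frac15,\frac14]$ | $\frac34$ | $\frac{58}9u^2-\frac{28}9u+\frac{133}{432}$ |

Each quadratic is convex and is negative at both endpoints of its range. This proves (7).

**Step 2: counting $U$.** Fix $\eta\in(0,\frac12]$ and $\rho>5/6$. As $z$ tends to 0 or 1,

$$\tfrac12(a^\eta+b^\eta)\to2^{\eta-1}<\tfrac56 .$$

Away from these endpoints, $h_{2/3}$ is bounded below by a positive constant. Hence for some $C>0$,

$$Th_\eta\le\tfrac56h_\eta+Ch_{2/3}\quad\text{on }[0,1].$$

Put $\delta=(\rho-\frac56)/C$ and $g=h_{2/3}+\delta h_\eta$. Then $Tg\le\rho g$. Since $T$ preserves inequalities, $T^dh_\eta\le\delta^{-1}\rho^dg=O(\rho^d)$, uniformly in $z$.

Every $s\in U$ has $h_\eta(Z_s)\ge(16N)^{-\eta}$. By Markov's inequality,

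$$|U|=O\big(N^{1+\eta+\log\rho}\big).$$

Taking $\eta$ small and $\rho$ close to $5/6$ completes the proof. ∎

## 7. What remains open

The optimal exponent for monotone majority formulas lies between 2 and 4.639, and we do not determine it. The lower bound on polar scaling in [13] implies that no $\mu<3.579$ is admissible. A substantial further gain therefore needs a different construction. It is also open whether the exponent of Theorem 1 can be reached deterministically.

## References

1. M. Ajtai, J. Komlós, E. Szemerédi. Sorting in $c\log n$ parallel steps. *Combinatorica* 3, 1983.
2. N. Alon. Explicit expanders of every degree and size. *Combinatorica* 41, 2021.
3. M. Bastani Parizi, E. Telatar. On the correlation between polarized BECs. arXiv, January 2013.
4. R. Boppana. Amplification of probabilistic Boolean formulas. FOCS 1985.
5. V. Chvátal. Lecture notes on the new AKS sorting network. Technical report, Rutgers University, 1992.
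6. M. Dubiner, U. Zwick. Amplification and percolation. FOCS 1992.
7. M. Dubiner, U. Zwick. Amplification by read-once formulas. *SIAM J. Comput.* 26, 1997.
8. O. Goldreich, A. Wigderson. Tiny families of functions with random properties. *Random Structures & Algorithms* 11, 1997.
9. S. Hoory, A. Magen, T. Pitassi. Monotone circuits for the majority function. RANDOM 2006.
10. R. Kaas, J. M. Buhrman. Mean, median and mode in binomial distributions. *Statistica Neerlandica* 34, 1980.
11. V. M. Khrapchenko. A method of obtaining lower bounds for the complexity of π-schemes. *Math. Notes* 10, 1971.
12. A. Kozachinskiy, V. Podolskii. Multiparty Karchmer–Wigderson games and threshold circuits. arXiv:2002.07444.
13. S. H. Hassani, K. Alishahi, R. Urbanke. Finite-length scaling for polar codes. *IEEE Trans. Inf. Theory* 60, 2014. arXiv:1304.4778.
14. V. Lecomte, P. Ramakrishnan. Optimal shallow circuits for majority. arXiv:2609.34029.
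15. T. Leighton, C. G. Plaxton. Hypercubic sorting networks. *SIAM J. Comput.* 27, 1998.
16. M. Mondelli, S. H. Hassani, R. Urbanke. Unified scaling of polar codes: error exponent, scaling exponent, moderate deviations, and error floors. *IEEE Trans. Inf. Theory* 62, 2016. arXiv:1501.02444.
17. L. G. Valiant. Short monotone formulae for the majority function. *J. Algorithms* 5, 1984.
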